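# Counting curves by self-intersection number: a product formula and a sharp Birman–Series theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an exact product formula for the multicurves carried by a train track with given weights, counted by self-intersection number. On a closed hyperbolic surface of genus $g$, the number of multicurves of length at most $L$ with $k$ self-intersections is then at most $p_{6g-6}(k)$ times the number of simple ones, where $p_{6g-6}$ is the coloured partition function. This is an asymptotic equality whenever $k=o(L^2/\log^2L)$. We deduce the growth rate of closed geodesics under any bound on self-intersection, the growth rate of curve types, and a sharp entropy inequality for geodesic currents whose equality case characterizes hyperbolic metrics. We also compute the Hausdorff dimension of the set of geodesics with any given subgeneric self-intersection rate, and answer a question of Lenzhen and Souto.

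## 1. Introduction

Let $\Sigma=\mathbb H^2/\Gamma$ be a closed oriented hyperbolic surface of genus $g$ and Euler characteristic $\chi$. Put
$$d=6g-6,\qquad c=\pi\sqrt{2|\chi|}.$$
Closed geodesics are primitive and unoriented unless stated otherwise. A *multicurve* is a nonempty finite multiset of closed geodesics, not necessarily simple. We write $\ell$ for length, $i$ for Bonahon's intersection form on geodesic currents, and $\iota(\mu)=\frac12 i(\mu,\mu)$. For a multicurve, $\iota$ is the minimal number of double points. We study three counting functions:

- $N(L,k)$, the number of multicurves with $\ell\le L$ and $\iota=k$;
- $G(L,K)$, the number of closed geodesics with $\ell\le L$ and $\iota\le K$;
- $\mathcal O(K)$, the number of mapping class group orbits of closed geodesics with $\iota\le K$.

### Previous results

Birman and Series [BS] showed that geodesics with boundedly many self-intersections form a set of Hausdorff dimension 1. Sapir [Sa2] extended this to subquadratic growth of self-intersections. Lenzhen and Souto [LS] studied the closure of the set of closed geodesics with $\iota\le f(\ell)$. At the other extreme, a typical closed geodesic has $\iota\sim\ell^2/c^2$ (Lalley [La]). The underlying question, posed explicitly in [Sa1], is how many geodesics lie between these extremes.

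*Fixed $k$.* Mirzakhani proved that $N(L,0)\sim B(\Sigma)L^d$ [Mi1], where $B(\Sigma)$ is the Thurston measure of the unit length ball. She also proved that each mapping class group orbit grows like a multiple of $L^d$ [Mi2]. Erlandsson and Souto [ES] computed $\lim N(L,k)/N(L,0)$ for $k=1,2$.

*Growing $K$.* Improving on Sapir [Sa1] and Torkaman [To], Parlier [Pa] proved
$$G(L,K)\le C_\Sigma(L+1)^{12(|\chi|+1)}e^{2\pi\sqrt{(|\chi|+1)K}}.$$
He asked whether the exponential growth rate for $K=\varepsilon L^2$ is asymptotic to $c\sqrt\varepsilon$ as $\varepsilon\to0$.

*Curve types.* Aougab and Souto [AS] placed $\log\mathcal O(K)/\sqrt{2|\chi|K}$ asymptotically between $\pi$ and $4$. (Their lower bound is proved with $i=2\iota$ in place of $\iota$, and we have converted it.)

*Entropy.* Torkaman [To] bounded the entropy of an ergodic unit-length current by $O(\sqrt\iota\log(1/\iota))$ as $\iota\to0$, and asked whether ergodicity is needed.

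### New results

Write $(q)_n=(1-q)\cdots(1-q^n)$. Train track terminology is recalled in §§2–3.

**Theorem A.** *Let $\tau$ be a complete train track on $\Sigma$, and let $w$ be nonnegative integer weights satisfying the switch conditions, not all zero. Summing over all multicurves carried by $\tau$ with weights $w$,*
$$\sum_\gamma q^{\iota(\gamma)}=\frac{\prod_{e\text{ large}}(q)_{w(e)}}{\prod_{e\text{ small}}(q)_{w(e)}}.$$

Every finite set of closed geodesics is carried by one complete track (Lemma 3.2), so this formula applies to all curves.

Define $p_d(k)$ by $\sum_k p_d(k)q^k=\prod_{j\ge1}(1-q^j)^{-d}$. Since $c=\pi\sqrt{2d/3}$, the classical estimates [An, Ch. 6] read
$$\sum_{k\le K}p_d(k)\le e^{c\sqrt K},\qquad p_d(k)\sim\frac1{\sqrt2}\Big(\frac d{24}\Big)^{\frac{d+1}4}k^{-\frac{d+3}4}e^{c\sqrt k}.\tag{1}$$
The first follows from $\sum_k p_d(k)e^{-tk}\le e^{d\pi^2/(6t)}$.

**Theorem B.**

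1. *For all $L$ and $k$, we have $N(L,k)\le p_d(k)\,N(L,0)$.*
2. *If $L\to\infty$ and $k=o(L^2/\log^2L)$, then $N(L,k)\sim p_d(k)\,B(\Sigma)\,L^d$.*

The values $p_d(1)=6g-6$ and $p_d(2)=9(g-1)(2g-1)$ agree with the two cases computed in [ES]. For connected curves we obtain logarithmic asymptotics in every range.

**Theorem C.** *As $L\to\infty$, uniformly in $K\ge0$,*
$$\log G(L,K)\sim d\log L+\min\{L,\,c\sqrt K\}.$$
*Moreover $\log\mathcal O(K)\sim c\sqrt K$ as $K\to\infty$.*

By Theorems B and C, the growth rate in Parlier's question is exactly $c\sqrt\varepsilon$ for every $\varepsilon\le c^{-2}$.

A nonzero current $\mu$ determines a probability measure $m_\mu$ on $T^1\Sigma$ invariant under the geodesic flow and the flip. Define its entropy by $h(\mu)=\ell(\mu)h(m_\mu)$. By Abramov's formula this does not depend on the hyperbolic metric. Let $\mathcal L_Y$ denote the Liouville current of a point $Y$ of Teichmüller space.

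**Theorem D.** *Every geodesic current satisfies*
$$h(\mu)^2\le\pi^2|\chi|\;i(\mu,\mu).$$
*Equality holds if and only if $\mu$ is a measured lamination or a multiple of some $\mathcal L_Y$.*

For the Liouville current of a negatively curved metric, this is Katok's inequality $h_{\rm Liou}^2\le2\pi|\chi|/\mathrm{Area}$ [Ka].

For $v\in T^1\Sigma$, let $I(v,T)$ be the number of transverse self-crossings of the geodesic segment $v(-T,T)$. Following [LS], let $X^t\subset PT\Sigma$ be the set of limits of tangent lines to closed geodesics with $\ell\to\infty$ and $\iota\le t\ell$. Let $\mathbb X$ be the set of tangent lines to those geodesics that fail to cross the support of some nonzero measured lamination.

Lenzhen and Souto showed that $\mathbb X$ is compact, has dimension less than 3, and equals $X^0:=\bigcap_t X^t$. They also showed that $X^\infty:=\overline{\bigcup_t X^t}$ is all of $PT\Sigma$. They asked whether $t\mapsto\dim_H X^t$ is continuous on $[0,\infty]$, and what its image is.

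**Theorem E.**

1. *For $0\le\kappa\le c^{-2}$, both sets*
$$\Big\{v:\lim_{T\to\infty}\frac{I(v,T)}{(2T)^2}=\kappa\Big\}\subset\Big\{v:\liminf_{T\to\infty}\frac{I(v,T)}{(2T)^2}\le\kappa\Big\}$$
*have Hausdorff dimension $1+2c\sqrt\kappa$.*
2. *For every finite $t$, $\dim_HX^t=\dim_H\mathbb X$. Thus the function of Lenzhen and Souto takes two values and jumps only at $\infty$.*

**Related ideas.** For orientable tracks, Theorem A can also be derived from the necklace bijection of Gessel and Reutenauer [GR]. Parlier's upper bound uses a related encoding by tuples of partitions. The shape of our formula was suggested by the $q$-Hermite matching formula of [ISV]. The lower bounds in Theorem C follow the strategy of [AS]. The equality case of Theorem D leads to Liouville's equation, as happens for Mallows permutations [St].

## 2. The product formula

We prove the formula for abstract tracks, because the induction does not preserve embeddability in $\Sigma$.

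A *track* is a finite graph each of whose components is a circle or is trivalent. Edges are called *branches* and vertices *switches*. At each switch the three half-branches are labelled *large*, *left* and *right*, and the last two are called *small*. On an oriented surface, left and right are as seen by a train arriving along the large half-branch. A branch is *large* if both its ends are large, and *small* if both are small.

A *train path* never backtracks, and passes through each switch between the large half-branch and a small one. A *$\tau$-multicurve* is a finite multiset of primitive closed train paths, without orientation or base point. Its *weight* $w(e)$ is the number of times it traverses the branch $e$. If $l_s,r_s$ are the left and right weights at a switch $s$, the large weight is $l_s+r_s$. This is the switch condition.

View a $\tau$-multicurve $\gamma$ as a map from a union of circles to $\tau$. The unordered pairs of distinct points with the same image form a compact 1-manifold. Its circle components come from repeated components of $\gamma$. We call its arc components *overlaps*.

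An overlap is thus a maximal stretch on which two strands run together. At each of its ends, travelling outwards, one strand goes left and the other goes right. The overlap is *crossing* if the same strand goes left at both ends. Let $\operatorname{cr}(\gamma)$ be the number of crossing overlaps, and set
$$Z_{\tau,w}(q)=\sum_{\gamma\text{ of weight }w}q^{\operatorname{cr}(\gamma)},\qquad \binom nk_q=\frac{(q)_n}{(q)_k(q)_{n-k}}.$$

**Theorem 2.1.** *For every track, all nonnegative integer weights satisfying the switch conditions, and $0<q<1$,*
$$Z_{\tau,w}(q)=\prod_s\binom{l_s+r_s}{l_s}_q^{1/2}=\frac{\prod_{e\text{ large}}(q)_{w(e)}}{\prod_{e\text{ small}}(q)_{w(e)}}.$$

*Proof.* For the second equality, note that each large half-branch contributes $(q)_{w(e)}^{1/2}$ and each small one contributes $(q)_{w(e)}^{-1/2}$.

We prove the first equality by induction on $\sum_s l_sr_s$. Deleting branches of weight zero and forgetting the resulting degenerate switches changes neither this sum nor either side. So assume all weights are positive. If there are no switches, both sides equal 1.

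Otherwise choose a switch $s$ maximizing $n=l_s+r_s$, and let $e$ be the branch containing its large half-branch. The other end of $e$ cannot be small, by maximality and positivity. So it is the large half-branch of a switch $s'\ne s$.

Write 1 for left and 2 for right. Let $A_1,A_2$ be the small half-branches at $s$, with weights $a_1,a_2$. Let $B_1,B_2$ be those at $s'$, with weights $b_1,b_2$.

Form a track $\tau'$ as follows. Delete $e,s,s'$, and make each of $A_1,A_2,B_1,B_2$ the large half-branch of a new switch. For $i,j\in\{1,2\}$, join the switch of $A_i$ to the switch of $B_j$ by a new branch $e_{ij}$. Give it label $j$ at the former switch and label $i$ at the latter.

Replacing each passage $A_i\,e\,B_j$ by $A_i\,e_{ij}\,B_j$ is a bijection on closed train paths. A $\tau$-multicurve of weight $w$ acquires weights $x_{ij}$ on the $e_{ij}$. Here $x$ is a nonnegative integer matrix with row sums $a_i$ and column sums $b_j$. Write $w_x$ for the resulting weights on $\tau'$.

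Consider two strands through $e$.

- If they have the same indices $(i,j)$, they stay together in both tracks.
- If they share exactly one index, their overlap ends here in both tracks, and the same strand goes left.
- If they share neither index, they have an overlap consisting of $e$ alone, which disappears in $\tau'$. It is crossing exactly when the indices are $(1,1)$ and $(2,2)$.

Therefore
$$Z_{\tau,w}=\sum_xq^{x_{11}x_{22}}Z_{\tau',w_x}.$$

In passing to $(\tau',w_x)$, the sum $\sum l_sr_s$ decreases by $2(x_{11}x_{22}+x_{12}x_{21})$. This is positive because $x$ has no zero row or column, so the induction hypothesis applies. Let $R$ be the product of the factors at the untouched switches, and put $E=\big((q)_{a_1}(q)_{a_2}(q)_{b_1}(q)_{b_2}\big)^{1/2}$. Then
$$Z_{\tau,w}=RE\sum_x\frac{q^{x_{11}x_{22}}}{\prod_{i,j}(q)_{x_{ij}}}.$$
The $q$-Vandermonde identity
$$\sum_xq^{x_{11}x_{22}}\binom{a_1}{x_{11}}_q\binom{a_2}{x_{21}}_q=\binom n{b_1}_q$$
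says that the last sum is $(q)_n/E^2$. Hence
$$Z_{\tau,w}=R\,\frac{(q)_n}E=R\binom n{a_1}_q^{1/2}\binom n{b_1}_q^{1/2}.\qquad\square$$

**Example.** Take the track dual to an ideal triangulation of the punctured torus, with weight 2 on the three large branches and 1 on the six small ones. The formula gives $(1+q)^3$. This counts the peripheral curve, three curves with one double point, three pairs of simple curves meeting twice, and one triple of simple curves meeting pairwise once.

**Corollary 2.2.** *If $\tau$ has $2d$ switches and all weights are at least $M\ge0$, then*
$$0\le p_d(k)-[q^k]Z_{\tau,w}\le2d\sum_{M<j\le k}p_d(k-j).$$

*Proof.* By Theorem 2.1, $Z_{\tau,w}=\prod_j(1-q^j)^{-m_j}$ with integer exponents
$$m_j=\tfrac12\sum_s\big(\mathbf 1_{l_s\ge j}+\mathbf 1_{r_s\ge j}-\mathbf 1_{l_s+r_s\ge j}\big).$$
We have $|m_j|\le d$ for all $j$, and $m_j=d$ for $j\le M$. Thus $\sum_k p_d(k)q^k=Z_{\tau,w}Q$, where $Q=\prod_{j>M}(1-q^j)^{-(d-m_j)}$.

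The series $Q$ counts partitions into parts larger than $M$, with at most $2d$ colours for each size. Removing one part shows that $0\le Q-1\le2d\sum_{j>M}q^jQ$ coefficientwise. Now multiply by $Z_{\tau,w}$, whose coefficients are nonnegative. $\square$

## 3. Train tracks on $\Sigma$

A *complete* track is a smoothly embedded birecurrent trivalent track whose complementary regions are discs with three cusps. It has $2d$ switches. We use the following standard facts [PH].

**(F1)** In the lift of a complete track to $\mathbb H^2$, bi-infinite train paths are embedded uniform quasigeodesics and are determined by their endpoints. The intersection of two of them is connected or empty.

**(F2)** Nonnegative real weights $w$ parametrize homeomorphically the measured laminations $\lambda_w$ carried by the track. Integer weights correspond to simple multicurves. Positive weights give an open subset of $\mathcal{ML}$.

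**(F3)** Suppose the complementary regions of a measured lamination are ideal triangles. Then it is carried with positive weights by a complete track, and lies in the interior of a tie neighbourhood, transverse to the ties. Almost every measured lamination is of this kind.

From [Bo] we use that $i$ is continuous, that the unit-length currents form a compact set, and that $\mathcal{ML}=\{\iota=0\}$. Also $i(\mathcal L_\Sigma,\cdot)=\ell$ and $i(\mathcal L_Y,\mathcal L_Y)=\pi^2|\chi|=c^2/2$.

**Lemma 3.1.** *For a complete track $\tau$, distinct $\tau$-multicurves give distinct multicurves on $\Sigma$, and $\operatorname{cr}=\iota$.*

*Proof.* Train paths are determined by their endpoints, so distinct primitive closed train paths represent distinct primitive classes. Overlaps correspond to $\Gamma$-orbits of unordered pairs of distinct lifts that meet, counted with multiplicity. Two distinct lifts have no common endpoint and meet in at most one segment. Their endpoints are therefore linked exactly when they meet in a crossing overlap. $\square$

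Theorem 2.1 and Lemma 3.1 prove Theorem A.

**Lemma 3.2.** *Every finite set of closed geodesics is carried by a single complete track.*

*Proof.* By [MS] there is a pseudo-Anosov class $\phi$ whose attracting lamination $\lambda$ has only ideal triangles as complementary regions. Choose $\tau$ for $\lambda$ as in (F3).

For every closed geodesic $\gamma$ we have $i(\phi^n\gamma,\lambda)\to0$. Hence any limit of tangent lines to the geodesics $\phi^n\gamma$ is tangent to a geodesic that does not cross $\lambda$. That geodesic is a leaf of $\lambda$, since an ideal triangle contains no complete geodesic other than its sides.

So for large $n$, the geodesic $\phi^n\gamma$ lies in the tie neighbourhood and is transverse to the ties. It is then carried by $\tau$. Thus $\phi^{-n}\tau$ carries the given finite set for large $n$. $\square$

The next lemma is an instance of the known principle that smoothing an essential crossing shortens curves; see [MT]. We include a proof.

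**Lemma 3.3.** *If $\gamma$ is carried by a complete track $\tau$ with weights $w$, then $\ell(\lambda_w)\le\ell(\gamma)$.*

*Proof.* Let $\gamma$ be shortest among the finitely many $\tau$-multicurves of weight $w$. It suffices to show that $\gamma$ has no crossing overlap, since then $\gamma=\lambda_w$.

Suppose it has one. Lift the two strands to bi-infinite train paths $\alpha,\beta$, oriented to agree on the overlap, and pick $x\in\alpha\cap\beta$. The geodesics $\alpha^*,\beta^*$ with the same endpoints cross at a point $x^*$.

Cut $\gamma$ at the image of $x$, and join the incoming part of each strand to the outgoing part of the other. This gives closed train paths of total weight $w$. After replacing powers by repeated components, they form a $\tau$-multicurve. The same surgery on the geodesic representative at $x^*$ gives broken geodesics with corners, of total length $\ell(\gamma)$. We get a contradiction once we show that the two results are homotopic.

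Let $a,b$ be the positive generators of the stabilizers of $\alpha,\beta$. If the strands lie on different circles of $\gamma$, both surgeries replace $a$ and $b$ by $ab$.

Otherwise, the elements $u\in\Gamma$ with $u\beta=\alpha$, ignoring orientation, form a coset of $\langle a\rangle$. Exactly one of them has $ux$ between $x$ and $ax$. For this $u$ put $v=u^{-1}a$. The surgery replaces $a$ by the pair $u,v$ if $u:\beta\to\alpha$ preserves orientation, and by $uv^{-1}$ if not. The same description holds for the geodesics. It remains to show, for each $u$ in the coset, that $ux$ follows $x$ on $\alpha$ exactly when $ux^*$ follows $x^*$ on $\alpha^*$.

Identify the closed disc minus the fixed points of $u$ with $\mathbb R\times[0,1]$, so that $u$ is translation by $(1,0)$. The endpoints $\alpha^\pm$ are linked with their $u$-translates. So they lie on one boundary line, say the bottom one, at distance greater than 1. Reversing $\alpha$ and $\alpha^*$ if necessary, assume $\alpha^+-\alpha^->1$.

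Let $f:[0,1]\to\mathbb R\times[0,1]$ parametrize either $\alpha$ or $\alpha^*$, with its endpoints. On the boundary of the triangle $0\le s\le t\le1$, the map $f(t)-f(s)$ runs from $0$ to $\alpha^+-\alpha^-$ in the upper half-plane and returns in the lower half-plane. It winds once around $(1,0)$, so $f(t)=uf(s)$ for some $s<t$.

For $\alpha^*$, this says that $ux^*$ follows $x^*$. For $\alpha$, it says that $uy$ follows $y$ for some $y\in\alpha\cap\beta$. This set is connected and $u$ has no fixed point on it, so $ux$ follows $x$. $\square$

## 4. Proof of Theorem B

**Part 1.** By Lemma 3.2, one complete track carries all multicurves of length at most $L$. If such a multicurve has weights $w$, then $\ell(\lambda_w)\le L$ by Lemma 3.3. So at most $N(L,0)$ weight systems occur. By Corollary 2.2, each accounts for at most $p_d(k)$ multicurves with $\iota=k$.

**Part 2.** We first prove the following claim.

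> If $\gamma_n$ are carried by a complete track $\tau$, with $w(\gamma_n)/L_n\to w$ and $\iota(\gamma_n)/L_n^2\to0$, then $\gamma_n/L_n\to\lambda_w$ as currents.

The currents $\gamma_n/L_n$ have bounded length. Any limit $\mu$ has $\iota(\mu)=0$, so it is a measured lamination. By (F1), the geodesics carried by the lifted track form a closed set. Those passing through a given lifted branch form a compact, relatively open subset. Thus $\mu$ is carried by $\tau$ with weights $w$, which proves the claim.

Now fix $\varepsilon>0$. By (F2) and (F3), we can choose disjoint compact sets $K_1,\dots,K_r\subset\mathcal{ML}\cap\{\ell<1\}$ such that:

- each $K_j$ has null boundary and lies in the positive cone of a complete track $\tau_j$;
- their total Thurston measure is at least $(1-\varepsilon)B(\Sigma)$.

By the definition of Thurston measure, $\bigcup_j LK_j$ contains at least $(1-\varepsilon-o(1))B(\Sigma)L^d$ simple multicurves. Their weights on the respective tracks are all at least $\delta L$, for some $\delta>0$.

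For each such $\lambda_w\in LK_j$, consider the $\tau_j$-multicurves $\gamma$ of weight $w$ with $\iota(\gamma)=k$. We may assume $k\ge1$. By Corollary 2.2 and (1), their number is at least
$$p_d(k)\Big(1-Ck^{(d+7)/4}e^{-c\delta L/(2\sqrt k)}\Big).$$
This is $(1-o(1))p_d(k)$, because $\sqrt k=o(L/\log L)$.

Choose disjoint neighbourhoods of the $K_j$ in the space of currents, all contained in $\{\ell<1\}$. By the claim, for large $L$ each $\gamma/L$ lies in the neighbourhood of its own $K_j$. So all these multicurves are distinct and have length at most $L$. Letting $\varepsilon\to0$ gives the lower bound, and Part 1 gives the upper bound. $\square$

In particular, for $L\ge1$ and $K\ge 0$,
$$G(L,K)\le N(L,0)\,e^{c\sqrt K}\le C_\Sigma L^de^{c\sqrt K}.\tag{2}$$

## 5. Proof of Theorem C

Let $\mathcal M$ be the compact space of flow-invariant probability measures on $T^1\Sigma$. Entropy is affine and upper semicontinuous on $\mathcal M$. Symmetrizing under the flip gives a continuous map $m\mapsto\mu_m$ to unit-length currents, with $h(\mu_m)=h(m)$. Write $\iota(m)=\iota(\mu_m)$.

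We use Kifer's large deviation theorem [Ki] in the following form.

**(LD)** *Let $\Pi(\mathcal U,T)$ be the number of primitive closed orbits of length at most $T$ whose normalized measure lies in $\mathcal U\subset\mathcal M$. If $\mathcal U$ is open, then $\liminf\frac1T\log\Pi(\mathcal U,T)\ge\sup_{\mathcal U}h$. If $\mathcal U$ is closed, then $\limsup\frac1T\log\Pi(\mathcal U,T)\le\sup_{\mathcal U}h$.*

**Upper bounds.** For $G$, combine (2) with Huber's bound $G(L,K)\le Ce^L$.

For $\mathcal O$, it suffices by (2) to show that each orbit contains a curve of length $O(K+1)$. Put a curve with $\iota\le K$ in minimal position. Its image is a graph with at most $2K+1$ edges, each traversed once. Add edges between its vertices until all faces are discs. Collapse a spanning tree, and then delete the edges dual to a spanning tree of the dual graph.

What remains is a cell decomposition with one vertex and one $4g$-gon. Each original edge has become a point, a side or a diagonal. So the curve has word length $O(K+1)$ in the remaining $2g$ loops. There are finitely many such decompositions up to mapping classes, which gives the required bound on length.

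**Lower bounds.** Fix $0<\varepsilon<1/2$. The normalized Liouville current of $\Sigma$ has entropy 1 and $\iota=c^{-2}$. By continuity and compactness, it has a neighbourhood $U$ among unit-length currents such that, for some constant $A$, all $\mu\in U$ and all currents $\nu$,
$$\iota(\mu)\le(1-\varepsilon)^{-2}c^{-2},\qquad A^{-1}\ell(\nu)\le i(\mu,\nu)\le A\ell(\nu).$$
Let $\mathcal A_T$ be the set of closed geodesics with $\gamma/\ell(\gamma)\in U$ and $T/2\le\ell(\gamma)\le(1-\varepsilon)T$. They satisfy $\iota(\gamma)\le T^2/c^2$. By (LD), $|\mathcal A_T|\ge e^{(1-\varepsilon)T-o(T)}$.

For a mapping class $\phi$, put $|\phi|=\ell(\phi^{-1}\mathcal L_\Sigma)$. Since $\ell(\phi\gamma)=i(\gamma,\phi^{-1}\mathcal L_\Sigma)$, every $\gamma\in\mathcal A_T$ satisfies
$$\frac{T}{2A}|\phi|\le\ell(\phi\gamma)\le AT|\phi|.\tag{3}$$
Likewise $|\phi|\asymp\ell(\phi\gamma_0)$ for a fixed filling curve $\gamma_0$. The orbit count for $\gamma_0$ [Sa1, Mi2] therefore gives $\#\{\phi:|\phi|\le R\}\asymp R^d$ for large $R$.

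By (3), a mapping class taking one element of $\mathcal A_T$ to another has $|\phi|\le2A$. So the map $(\phi,\gamma)\mapsto\phi\gamma$, for $\gamma\in\mathcal A_T$, has fibres of size bounded independently of $T$. Taking $T=c\sqrt K$ gives $\mathcal O(K)\ge C^{-1}|\mathcal A_T|$.

For $G$, take $T=\min\{L,c\sqrt K\}$, and use the identity together with all $\phi$ satisfying $|\phi|\le L/(AT)$. This gives
$$G(L,K)\ge C^{-1}(L/T)^d|\mathcal A_T|.$$
Letting $\varepsilon\to0$ proves the lower bound for $\mathcal O$, and the lower bound for $G$ along sequences with $T\to\infty$. If $T$ stays bounded, use $G(L,0)\asymp L^d$ [Mi1]. $\square$

## 6. Proof of Theorem D

### The inequality

Let $m\in\mathcal M$ and $\kappa>\iota(m)$. Apply (LD) to the open set $\{\iota<\kappa\}$, and then (2):
$$h(m)\le\liminf_{T\to\infty}\frac1T\log\big(2G(T,\kappa T^2)\big)\le c\sqrt\kappa.$$
Hence
$$h(m)\le c\sqrt{\iota(m)}.\tag{4}$$
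By homogeneity this is the stated inequality.

For a measured lamination both sides vanish. For $\mathcal L_Y$, computing on $Y$ gives $h(\mathcal L_Y)=\pi^2|\chi|$, so equality holds.

### The equality case

Suppose that equality holds and $i(\mu,\mu)>0$. Scale $\mu$ so that $h(\mu)=i(\mu,\mu)=\pi^2|\chi|$.

**Step 1: removing atoms.** Write $\mu=\mu'+\mu''$, where $\mu''$ is the atomic part. It is a countable sum of weighted closed geodesics, so $h(\mu')=h(\mu)$. The inequality for $\mu'$ then forces $i(\mu',\mu')=i(\mu,\mu)$. So $\mu'$ is also an equality case, and $i(\mu',\mu'')=0$. If $\mu'$ is a Liouville current, this implies $\mu''=0$. We may therefore assume that $\mu$ has no atoms.

**Step 2: $m_\mu$ is an equilibrium state.** Entropy is additive on currents. Applying the inequality to $\mu+t\nu$ and comparing first-order terms in $t$ gives
$$h(\nu)\le i(\mu,\nu)\quad\text{for every current }\nu,\tag{5}$$
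with equality for $\nu=\mu$.

The geodesics through a point $x\in\mathbb H^2$ form a $\mu$-null set. Indeed, by Poincaré recurrence almost all of them pass through a second point of $\Gamma x$, and only countably many geodesics do so. Consequently
$$D(x,y)=\mu\{\text{geodesics separating }x\text{ from }y\}$$
is a continuous $\Gamma$-invariant pseudometric, additive along geodesics.

Let $g_t$ be the geodesic flow and $v(t)$ the base point of $g_tv$. Using lifts, define continuous functions on $T^1\Sigma$ by
$$F(v)=D(v(0),v(1)),\qquad W(v)=\int_0^1D(v(0),v(s))\,ds.$$
Additivity gives
$$\int_0^TF(g_tv)\,dt=D(v(0),v(T))+W(g_Tv)-W(v).\tag{6}$$
Thus $\int F\,dm=i(\mu,\mu_m)$ for periodic measures, and by density for all $m\in\mathcal M$. By (5), the potential $-F$ has pressure zero and $m_\mu$ is an equilibrium state for it.

By (6) and the triangle inequality, the integrals of $F$ over fellow-travelling orbit segments differ by a bounded amount. This is the Bowen property. For a mixing Anosov flow, a continuous potential with this property has a unique equilibrium state, and that state is a Gibbs measure ([Fr]; see also [FH, §7.3]). So for a small fixed $\epsilon>0$,
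$$m_\mu(B(v,T))\asymp\exp\Big(-\int_0^TF(g_tv)\,dt\Big),\tag{7}$$
where $B(v,T)$ is the set of vectors staying $\epsilon$-close to $v$ during $[0,T]$. In particular $\mu$ has full support, and so $\theta:=\min F>0$.

**Step 3: $F$ is Hölder.** Fix $x\in\mathbb H^2$ and a small $r>0$. Let $\{v_j\}$ be a maximal $r$-separated set of unit vectors at $x$. Put $T=\log(1/r)-C_0$, with $C_0$ a large constant.

The two-sided balls $g_TB(g_{-T}v_j,2T)$ cover all vectors $g_tv$ with $0\le t\le\epsilon/2$ and $v$ based within $r$ of $x$. By (7), the $j$th of these has measure at most $Ce^{-\theta T}m_\mu(B(v_j,T))$. The one-sided balls $B(v_j,T)$ have bounded overlap. Summing over $j$, the geodesics passing within $r$ of $x$ have $\mu$-measure $O(r^\theta)$, uniformly in $x$.

Hence $D(x,y)=O(\operatorname{dist}(x,y)^\theta)$ for nearby points, and $F$ is Hölder.

**Step 4: Liouville's equation.** Equilibrium states of Hölder potentials have the following product structure [PPS, Chs. 3 and 6]. There are finite nonatomic measures $\nu_\pm$ of full support on $\partial\mathbb H^2$ such that
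$$d\mu(\xi,\eta)=e^{\Psi(\xi,\eta)}\,d\nu_-(\xi)\,d\nu_+(\eta).$$
Here $\Psi$ is the continuous function
$$\Psi(\xi,\eta)=\lim_{y\to\xi,\ z\to\eta}\Big(\int_y^oF+\int_o^zF-\int_y^zF\Big).$$
The integrals are along oriented geodesic segments, and $y,z$ move along rays from a base point $o$.

Let $\xi_0,\xi,\eta_0,\eta$ be in cyclic order, and put $M(\xi,\eta)=\mu([\xi_0,\xi]\times[\eta_0,\eta])$. We claim that
$$\Psi(\xi_0,\eta_0)+\Psi(\xi,\eta)-\Psi(\xi_0,\eta)-\Psi(\xi,\eta_0)=-2M(\xi,\eta).\tag{8}$$
Let $y_0,y,z_0,z$ tend to the four points. The integrals involving $o$ cancel. Apply (6) to the others. The terms in $W$ cancel in the limit, because the two segments at each vertex meet at an angle tending to zero. So the left side of (8) is minus the limit of
$$D(y_0,z_0)+D(y,z)-D(y_0,z)-D(y,z_0).$$
The four points form a convex quadrilateral. A geodesic contributes 2 to this expression if it separates $\{y_0,z\}$ from $\{y,z_0\}$, and 0 otherwise. The contributing geodesics all meet a fixed compact set, and the boundary of the box is null. Dominated convergence gives (8).

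Fix $\xi_0,\eta_0$, and introduce coordinates on the two arcs between them:
$$s(\xi)=\int_{[\xi_0,\xi]}e^{\Psi(\cdot,\eta_0)}\,d\nu_-,\qquad t(\eta)=\int_{[\eta_0,\eta]}e^{\Psi(\xi_0,\cdot)-\Psi(\xi_0,\eta_0)}\,d\nu_+.$$
These are continuous and strictly increasing. By (8), $d\mu=e^{-2M}ds\,dt$, that is,
$$M(s,t)=\int_0^s\!\!\int_0^te^{-2M}.$$
The function $e^{-2M}$ is Lipschitz in $M\ge0$, so Picard iteration shows that this equation has only one continuous nonnegative solution. Therefore
$$M=\log(1+st),\qquad d\mu=\frac{ds\,dt}{(1+st)^2}.$$

Both coordinates range over all of $[0,\infty)$. To see this, note that $[\xi_0,\eta_0)\times[\eta_0,\eta]$ contains every geodesic crossing a sufficiently distant subray of $(\xi_0,\eta_0)$, towards $\eta_0$, at angle greater than $\pi/4$. By full support and compactness of $\Sigma$, each unit segment of that ray contributes a definite amount of measure. So $M\to\infty$, and hence $s\to\infty$, as $\xi\to\eta_0$. The same argument applies to $t$.

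The opposite box therefore has measure
$$M'=\mu([\xi,\eta_0]\times[\eta,\xi_0])=\int_s^\infty\!\!\int_t^\infty\frac{dt'\,ds'}{(1+s't')^2}=\log\Big(1+\frac1{st}\Big).$$
Hence $e^{-M}+e^{-M'}=1$ for every pair of opposite boxes. By Bonahon [Bo, Theorem 13], this identity characterizes the Liouville currents of hyperbolic structures. $\square$

Write $m_Y\in\mathcal M$ for the measure on $T^1\Sigma$ determined by $\mathcal L_Y$. It is ergodic, and
$$h(m_Y)=c\sqrt{\iota(m_Y)}=\frac{c^2}{2\,i(\mathcal L_\Sigma,\mathcal L_Y)}.\tag{9}$$
The function $Y\mapsto i(\mathcal L_\Sigma,\mathcal L_Y)$ is continuous and proper [Bo]. So (9) takes every value in $(0,1]$.

It follows that a random geodesic conditioned to have few self-intersections looks like a random geodesic of another hyperbolic metric.

**Corollary 6.1.** *Let $0<\kappa\le c^{-2}$. The number of closed geodesics with $\ell(\gamma)\le L$ and $\iota(\gamma)\le\kappa\ell(\gamma)^2$ is $e^{(c\sqrt\kappa+o(1))L}$. All but an exponentially small proportion of them have normalized measure in any given open neighbourhood of $\{m_Y:\iota(m_Y)=\kappa\}$.*

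*Proof.* For the count, apply (LD) to $\{\iota<\kappa\}$ and $\{\iota\le\kappa\}$, using (4) and (9). Now remove the neighbourhood from the second set. By upper semicontinuity and Theorem D, the maximum of $h$ on what remains is less than $c\sqrt\kappa$. Apply (LD) again. $\square$

## 7. Proof of Theorem E

We use two standard facts.

**(D)** An ergodic $m\in\mathcal M$ has dimension $1+2h(m)$. This is Young's formula; see [BW] for flows. In particular, every set of full $m$-measure has at least this dimension.

**(S)** By specification [FH], there is a constant $R$ with the following property. For all $v$ and $T\ge1$ there is a closed orbit $\gamma_{v,T}$, possibly traversed several times, that lifts to a segment with endpoints within $R$ of those of a lift of $v[-T,T]$.

The two segments in (S) are exponentially close away from their ends. So $v$ lies within $Ce^{-T}$ of $\gamma_{v,T}$. Also, the distance between the normalized measure of $\gamma_{v,T}$ and the empirical measure $m_{v,T}$ of $v[-T,T]$ tends to zero uniformly as $T\to\infty$.

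The following is a version of a standard argument of Bowen.

**Lemma 7.1.** *Let $\mathcal K\subset\mathcal M$ be closed and nonempty. The set of $v$ for which $m_{v,T}$ has an accumulation point in $\mathcal K$ has dimension at most $1+2\max_{\mathcal K}h$.*

*Proof.* Take $h_1>\max_{\mathcal K}h$, and a closed neighbourhood $\mathcal K'$ of $\mathcal K$ in $\mathcal M$ with $\max_{\mathcal K'}h<h_1$. For infinitely many integers $T$, such a $v$ lies within $Ce^{-T}$ of a closed orbit of length at most $2T+2R$ whose measure is in $\mathcal K'$.

By (LD) there are $O(e^{2h_1T})$ such orbits. The $Ce^{-T}$-neighbourhood of each is covered by $O(Te^T)$ balls of radius $e^{-T}$. The series $\sum_T Te^{(1+2h_1-s)T}$ converges for $s>1+2h_1$, so the $s$-dimensional Hausdorff measure of the set is zero. $\square$

**Part 1.** We claim that
$$I(v,T)=\iota(\gamma_{v,T})+O(T),$$
where an $n$-fold traversal of $\gamma$ is regarded as the current $n\gamma$.

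For a segment $\sigma\subset\mathbb H^2$, the number of self-crossings of its projection is half the number of $u\in\Gamma$ for which $u\sigma$ crosses $\sigma$. Move the endpoints of $\sigma$ continuously by at most $R$. A crossing can appear or disappear only when an endpoint of one segment lies on the other. Then $u$ or $u^{-1}$ takes an endpoint of $\sigma$ to within $2R$ of $\sigma$, and this holds for only $O(T)$ elements $u$. The claim follows.

Hence $I(v,T_n)/(2T_n)^2\to\iota(m)$ whenever $m_{v,T_n}\to m$. The upper bound now follows from Lemma 7.1 with $\mathcal K=\{\iota\le\kappa\}$, together with (4).

For the lower bound with $\kappa>0$, choose $Y$ with $\iota(m_Y)=\kappa$. By the ergodic theorem, the smaller set has full $m_Y$-measure. Its dimension is at least $1+2c\sqrt\kappa$, by (D) and (9). For $\kappa=0$, it contains a simple closed geodesic.

**Part 2.** Lift $X^t$ and $\mathbb X$ to $T^1\Sigma$, and let $v\in X^t$. Then $v=\lim v_n$, where $v_n$ is tangent to a closed geodesic $\gamma_n$ with $\ell(\gamma_n)\to\infty$ and $\iota(\gamma_n)\le t\ell(\gamma_n)$. After passing to a subsequence, $\gamma_n/\ell(\gamma_n)$ converges to a unit-length current $\lambda$. Since $\iota(\lambda)=0$, it is a measured lamination.

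Let $J_T(v,\mu)$ be the $\mu$-measure of the geodesics transversally crossing a lift of the open segment $v(-T,T)$. This is lower semicontinuous in $(v,\mu)$. Once $\ell(\gamma_n)>2T$, we have $J_T(v_n,\gamma_n)\le2\iota(\gamma_n)$. Therefore $J_T(v,\lambda)\le2t$ for all $T$.

So the whole geodesic through $v$ has finite transverse measure, and $J_T(g_sv,\lambda)\to0$ as $s\to\pm\infty$. By lower semicontinuity, every accumulation point of $g_sv$ is tangent to a geodesic not crossing $\lambda$, and so lies in $\mathbb X$. Thus all accumulation points of $m_{v,T}$ lie in the closed set $\mathcal K$ of invariant measures supported on $\mathbb X$.

By Lemma 7.1, ergodic decomposition and (D),
$$\dim_HX^t\le1+2\max_{\mathcal K}h\le\dim_H\mathbb X.$$
Since $\mathbb X\subset X^t$, equality holds. $\square$
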